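\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sol}{{\rm Sol}_3}
\newcommand{\Per}{{\rm Per}}
\newcommand{\Vol}{{\rm Vol}}
\newcommand{\spt}{{\rm spt}\,}
\newcommand{\dist}{{\rm dist}}
\newcommand{\dv}{{\rm div}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\Large\bf Stable surfaces above the critical mean curvature\\[1mm] in Sol geometry}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that $\Sol$, with any left invariant metric, contains complete, properly embedded, stable surfaces of constant mean curvature $H$ for every small $H>0$. Its critical mean curvature is zero, so the Stability Conjecture of Meeks, Mira, P\'erez and Ros fails in this Thurston geometry. More generally:
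\begin{itemize}
\item For \emph{every} Riemannian metric on a closed three-manifold that admits Sol geometry, some finite cover contains closed embedded stable $H$-surfaces for all small $H\ge0$. Their fundamental groups map onto finite index subgroups of the ambient one.
\item The conjecture also fails on a nonempty open set of non-unimodular metric Lie groups.
\end{itemize}
\end{abstract}

\section{Introduction}

A two-sided surface $\Sigma$ of constant mean curvature $H$ (an $H$-surface) in a Riemannian three-manifold is a critical point of ${\rm Area}-2H\,\Vol$. It is \emph{stable} if
$$\int_\Sigma\big(|II|^2+{\rm Ric}(\nu,\nu)\big)\psi^2\le\int_\Sigma|\nabla\psi|^2\qquad\text{for all }\psi\in C_0^\infty(\Sigma),$$
where $II$ is the second fundamental form and $\nu$ the unit normal. No volume constraint is imposed.

For which $H\ge0$ does a homogeneous three-manifold $X$ contain a complete stable $H$-surface? The answer is $H=0$ in $\R^3$ and $H\le1$ in $\mathbb H^3$ (see \cite{dS}). In other spaces the question has been studied by writing the stability operator as $\Delta+V-aK$ and estimating the distance to the boundary (see \cite{FCS,MPR}). This gives $H\le1/\sqrt3$ in $\mathbb H^2\times\R$ and in $\Sol$ with its standard metric \cite{NR,R}.

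The expected sharp bound is the \emph{critical mean curvature} $H(X)$, the infimum of $\max|H_\Sigma|$ over all closed orientable surfaces immersed in $X$. For $X$ noncompact and simply connected, it is half the Cheeger constant. For a semidirect product $\R^2\rtimes_B\R$ with its canonical metric, it is $|{\rm trace}\,B|/2$ (see \cite{MMPR}). In particular, $H(\Sol)=0$. In the spaces $\mathbb E(\kappa,\tau)$, the sharp bound was obtained by Espinar \cite{E} under an integrability or decay condition on the potential, and by Manzano-P\'erez-Rodr\'iguez \cite{MaPR} for parabolic surfaces. Meeks, Mira, P\'erez and Ros proposed that no extra condition is needed (see the open problems in \cite{MP}):

\begin{quote}
{\bf Stability Conjecture.} {\it If $X$ is a metric Lie group diffeomorphic to $\R^3$, then the supremum of the mean curvatures of its complete stable $H$-surfaces is $H(X)$.}
\end{quote}

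We show that this fails in $\Sol$, for a reason that does not depend on the metric being homogeneous.

\begin{quote}
{\bf Theorem \ref{main}.} {\it Let $M$ be a closed three-manifold that admits Sol geometry, endowed with an arbitrary Riemannian metric. There are a finite cover $M'$ and $H_0>0$ such that, for every $H\in[0,H_0]$, $M'$ contains a closed, connected, embedded, stable $H$-surface whose fundamental group maps onto a finite index subgroup of $\pi_1(M)$.}
\end{quote}

\begin{quote}
{\bf Corollary \ref{sol}.} {\it For every left invariant metric on $\Sol$ and every small $H\ge0$, there is a complete, connected, properly embedded, stable $H$-surface in $\Sol$ that is invariant under a cocompact lattice.}
\end{quote}

Thus the condition $H>H(X)$ implies neither a Distance Lemma nor the compactness of complete $H$-surfaces of finite index. The construction also survives a perturbation of the group, although the perturbed groups in general have no lattices.

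\begin{quote}
{\bf Theorem \ref{nonuni}.} {\it Let $B_0$ be a real $2\times2$ matrix with trace zero and negative determinant. There is $H_0>0$ such that, for every $B$ close enough to $B_0$ and every $H\in[0,H_0]$, the group $\R^2\rtimes_B\R$ with its canonical metric contains a complete, connected, noncompact, properly embedded, stable $H$-surface.}
\end{quote}

Since $|{\rm trace}\,B|/2<H_0$ near $B_0$, the conjecture fails on an open set of non-unimodular groups. We do not estimate $H_0$, and we make no claim about the spaces $\mathbb E(\kappa,\tau)$.

The closest earlier examples are the stable hypersurfaces of $\mathbb H^n$, $n\ge4$, with mean curvature above that of the horospheres, found by Gaia-Mazzeo-Miranda \cite{GMM} by a different method. Theorem \ref{main} is also of interest for $H=0$. In a Seifert manifold with a geometric metric, closed embedded two-sided stable minimal surfaces are vertical or horizontal, by a theorem of Pitts-Rubinstein (see \cite{Li}). Ours are compressible and have genus at least two. Marques-Neves \cite{MN} construct virtually embedded stable minimal surfaces of arbitrarily large area under a topological hypothesis that leaves out the Sol manifolds. Corollary \ref{area} supplies such surfaces in every metric on a Sol manifold.

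The plan is to minimize ${\rm Area}-2H\,\Vol$ among the sets that contain one obstacle and avoid another, and to choose the obstacles so that the minimizer touches neither. Section \ref{Sec:Preli} fixes the notation. In Section \ref{Sec:Sub} we prove two filling principles: a minimizer fills the space between two wide horizontal plates, and it fills a long narrow trough. The second uses the alternative between foliations and gaps for periodic minimizers, which comes from Moser and Bangert \cite{Mo,Ba} (see also \cite{AB,CL}), and correctors as in periodic homogenization \cite{AL}.

In Section \ref{Sec:Obs} we build the obstacles out of thickened saddles, shaped like a fundamental piece of Scherk's surface (see \cite{Me} for Scherk surfaces in $\Sol$). The first principle produces walls joining each saddle to other saddles far above and below it. The second then pushes the boundary of the minimizer off the saddle. The main results are proved in Section \ref{Sec:Stable}, and the Appendix contains the proofs of some standard facts.

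\section{Notation and preliminary results}\label{Sec:Preli}

We write points of $\R^3$ as $(u,z)$ with $u=(x,y)$, and set $D_z={\rm diag}(e^z,e^{-z})$. The group $\Sol$ is $\R^3$ with the product
$$(u,z)(u',z')=(u+D_{-z}u',z+z').$$
A closed manifold that admits Sol geometry is finitely covered by some $\Gamma\backslash\Sol$ with $\Gamma=\Lambda_0\rtimes t\Z$ (see \cite{Sc}). Here $t>0$, $\Lambda_0\subset\R^2$ is a lattice with $D_t\Lambda_0=\Lambda_0$, and $\Gamma$ is generated by the horizontal translations in $\Lambda_0$ and by
$$\tau(u,z)=(D_{-t}u,z+t).$$
Since $\Lambda_0$ is discrete and $D_t$-invariant, it has no nonzero vector on a coordinate axis. So both axes project densely to $\R^2/\Lambda_0$. After conjugating $\Gamma$ by some $(0,z_0)$, we assume that $\Lambda_0$ contains a vector $(r_0,\pm r_0)$ with $r_0>0$.

Throughout, $g$ is a smooth $\Gamma$-invariant metric on $\Sol$, and $g_\lambda$ is its pullback by the automorphism $(u,z)\mapsto(\lambda u,z)$. The automorphism $(x,y,z)\mapsto(y,x,-z)$ carries $(\Gamma,g)$ to a pair of the same kind. Hence each result below has a \emph{mirror} version, with $x$ and $y$ exchanged and $z$ reversed.

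We use the basic theory of sets of finite perimeter \cite{Mag,Mor}. In particular, in dimension three a local minimizer of $\Per-2H\,\Vol$ is bounded by a smooth embedded stable $H$-surface, and such minimizers are compact under $L^1_{loc}$ convergence. We also use
\begin{equation}\label{submod}
\Per(E\cup F)+\Per(E\cap F)\le\Per(E)+\Per(F).
\end{equation}

Inequality \eqref{submod} gives the following familiar \emph{lifting principle}. Suppose that $\Per-2H\,\Vol$ is minimized in a class of sets closed under unions and intersections, and that the corresponding problem on a finite regular cover has a minimizer. The union of its deck translates is again a minimizer, and it descends to the base. Therefore the lift of any minimizer on the base is a minimizer on the cover.

\begin{definition}
Let $O$ be open and $\eps\ge0$. A set $G$ of locally finite perimeter in $O$ is {\bf $\eps$-subminimizing} in $O$ if
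$$\Per(G;B)\le\Per(G\setminus W;B)+\eps\,\Vol(W)$$
whenever $W\subset G$ is measurable, $B$ is open and $W\Subset B\Subset O$. If $\eps=0$, we call $G$ {\bf subminimizing}. We denote by $\spt G$ the set of points of $O$ all of whose neighborhoods meet $G$ in positive volume.
\end{definition}

The next two lemmas are standard, and are proved in the Appendix.

\begin{lemma}\label{basic}
\begin{enumerate}
\item[(a)] There are $c_0\in(0,1/2)$ and $r_1>0$, depending only on local bounds for the metric, with the following property. If $G$ is $1$-subminimizing in $O$, then $\Vol(G\cap B)\ge c_0\Vol(B)$ for every ball $B\Subset O$ of radius at most $r_1$ centered on $\spt G$.
\item[(b)] Let $G_k$ be $\eps_k$-subminimizing in $O$ for metrics $g_k$, where $\eps_k\to0$ and $g_k\to g$ locally uniformly. A subsequence converges in $L^1_{loc}$ to a subminimizing set $G$, and limits in $O$ of points of $\spt G_k$ belong to $\spt G$.
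\item[(c)] If $G$ is subminimizing, a smooth function $\Phi$ with $\nabla\Phi\ne0$ and $\dv(\nabla\Phi/|\nabla\Phi|)<0$ has no local minimum on $\spt G$.
\item[(d)] Let $G$ be subminimizing in $O$. Let $\Omega$ and $O'$ be open, with $\overline\Omega\cap O'\subset O$ and $\partial\Omega\cap O'\cap\spt G=\emptyset$. Then $G\cap\Omega$ is subminimizing in $O'$.
\end{enumerate}
\end{lemma}

Set $\widehat M=\Lambda_0\backslash\Sol=\mathbb T^2\times\R$. A \emph{least fiber} is a surface of least area among the closed connected embedded surfaces that separate the two ends of $\widehat M$. For a surface $S$ separating the ends, $S^+$ and $S^-$ denote the open regions above and below it. We use the same letters for objects in $\widehat M$ and their preimages in $\Sol$.

\begin{lemma}\label{fibers}
\begin{enumerate}
\item[(a)] Least fibers exist, and any two are disjoint or equal.
\item[(b)] The preimage in $\Sol$ of a least fiber $S$ is connected, and $S^+\subset\Sol$ minimizes perimeter under compactly supported modifications.
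\item[(c)] If $\Gamma$-invariant metrics $g_k$ converge smoothly to $g$, then least fibers for $g_k$ that meet a fixed compact set subconverge smoothly to a least fiber for $g$.
\item[(d)] Either the least fibers are the level sets of a smooth proper submersion $f:\widehat M\to\R$, or there is a {\bf gap}: two least fibers $S_0$ and $S_1\subset S_0^+$ such that no least fiber meets $S_0^+\cap S_1^-$.
\end{enumerate}
\end{lemma}

\section{Subminimizing sets in periodic metrics}\label{Sec:Sub}

We state the two filling principles in terms of the complement of the set that does the filling. The first says that a subminimizing set cannot reach far into a horizontal slab.

\begin{lemma}\label{slab}
For each $b>0$ there is $r=r(g,b)$ with the following property. Let $Q$ be the open square of half-side $r$ centered at $u\in\R^2$. If $G\subset\{|z|\le b\}$ is subminimizing in $Q\times\R$, then $\spt G$ misses $\{u\}\times\R$.
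\end{lemma}
\begin{proof}
On $\{|z|\le b+1\}$ the metric $g$ is uniformly equivalent to the Euclidean one. Let $Q_\rho$ be the concentric square of half-side $\rho<r$, and let $v(\rho)=\Vol(G\cap(Q_\rho\times\R))$. For almost every $\rho$,
$$v(\rho)\le C\,\Per(G;Q_\rho\times\R)\le C'v'(\rho).$$
The first inequality follows by integrating along vertical lines, and the second by removing $G\cap(Q_\rho\times\R)$ from $G$. If $\spt G$ meets the axis, then $v(1)\ge c>0$ by Lemma \ref{basic}(a), so $v(\rho)\ge c\,e^{(\rho-1)/C'}$. Since $v(\rho)\le C''\rho^2$, this is impossible when $r$ is large.
\end{proof}

For the second principle we begin with a single period in $z$. It is essential that the length required is linear in the width $w$.

\begin{lemma}\label{step}
There is $L_0=L_0(g)$ with the following property. Let $w\ge1$ and $(x_0,y_0)\in\R^2$. Suppose that $G$ is subminimizing in $\{|y-y_0|<L_0w,\ z<L_0\}$ and is contained in $\{|x-x_0|\le w,\ z\ge0\}$. Then $\spt G$ has no point with $y=y_0$ and $z\le t$.
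\end{lemma}
\begin{proof}
We follow the alternative in Lemma \ref{fibers}(d). All constants are independent of $w$, $x_0$, $y_0$ and $L_0$, and $L_0$ is chosen last.

\medskip\noindent{\it Case 1: the least fibers are the level sets of $f$.} We take $f$ increasing towards the upper end. Choose $a<b$ with $f>a$ on $\{z\ge0\}$ and $f\le b$ on $\{z\le t\}$. We work in $\{a-1\le f\le b+2\}$, which is compact in $\widehat M$, and we require $z<L_0$ there.

Let $\varphi=1/|\nabla f|$, and let $\nabla^\top$ be the gradient along the level sets. Since these are minimal, for $\nabla\psi$ small we have
\begin{equation}\label{expand}
\dv\frac{\nabla(f+\psi)}{|\nabla(f+\psi)|}=\mathcal D\psi+O\big(|\nabla\psi|^2+|\nabla\psi||\nabla^2\psi|\big),
\end{equation}
where, on each level set $S$,
$$\mathcal D\psi=\dv(\varphi\nabla^\top\psi)=\varphi^{-1}\dv_S(\varphi^2\nabla^\top\psi).$$
On $\widehat M$, the equation $\mathcal D\theta=\omega$ has a smooth solution whenever $\omega$ is smooth and $\int_S\varphi\,\omega=0$ on every level set.

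This applies to $\mathcal Dx$ and $\mathcal Dy$, because $\nabla x$ and $\nabla y$ descend to $\widehat M$. So there are functions $\xi,\zeta$ with $\mathcal D\xi=\mathcal D\zeta=0$ such that $\xi-x$ and $\zeta-y$ are $\Lambda_0$-periodic. The function $\xi$ is unbounded on the connected preimage of each $S$, so $\nabla^\top\xi\not\equiv0$ on $S$. Hence, for a large constant $m$, the periodic function
$$\omega=2\varphi\big(|\nabla^\top\zeta|^2-m|\nabla^\top\xi|^2\big)$$
has $\varphi$-weighted mean $\bar\omega\le-1$ on every level set under consideration. Let $\theta$ be a periodic solution of $\mathcal D\theta=\bar\omega-\omega$.

Let $p\in\spt G$ have $f(p)\le b$ and second coordinate $y_p$. Set
$$q=(\zeta-y_p)^2-m(\xi-x_0)^2+\theta,\qquad\text{so that}\quad\mathcal Dq\le-1.$$
On $\{|x-x_0|\le w\}$ we have $q=(y-y_p)^2+O(|y-y_p|+w^2)$. So we can fix $R$ such that $q\ge q(p)+w^2$ at the points of this set with $|y-y_p|=Rw$. For $|x-x_0|\le2w$ and $|y-y_p|\le Rw$,
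$$|q|\le Cw^2,\qquad|\nabla q|+|\nabla^2q|\le Cw.$$
By \eqref{expand}, for a small fixed $\eps>0$ the function $\Phi=f+\eps q/w^2$ satisfies there
$$|\Phi-f|<\frac12,\qquad\nabla\Phi\ne0,\qquad\dv\frac{\nabla\Phi}{|\nabla\Phi|}\le\frac{-\eps+C\eps^2}{w^2}<0.$$

Assume $|y_p-y_0|+Rw<L_0w$. Let $p'$ minimize $\Phi$ on the compact set $\spt G\cap\{|y-y_p|\le Rw,\ f\le b+1\}$. Since $\Phi(p')\le\Phi(p)$, we have $f(p')<b+1$. Lemma \ref{basic}(c) then forces $|y_{p'}-y_p|=Rw$, and so
$$f(p')\le f(p)-\eps.$$
If $\spt G$ had a point with $y=y_0$ and $z\le t$, then for $L_0$ large we could repeat this step more than $(b-a)/\eps$ times. This contradicts $f>a$ on $\spt G$.

\medskip\noindent{\it Case 2: there is a gap.} Applying a power of $\tau$, we assume that $S_0$ and $S_1$ lie in $\{t<z<b\}$ for some $b$, and we require $L_0>b+1$. Choose a surface $S_*$ in the gap, parallel to $S_1$, with a tubular neighborhood $\mathcal N$ whose closure lies in the gap.

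The union of the least fibers is closed and $\tau$-invariant. So there is a smooth $\Gamma$-invariant function $0\le\chi\le1$ that vanishes near this union and equals $1$ on $\mathcal N$. By Lemma \ref{fibers}(c), for small $c>0$ the least fibers of $g'=(1-c\chi)g$ avoid the support of $\chi$. The least areas for $g$ and $g'$ therefore agree, and $S_1$ is a least fiber for $g'$.

For $\rho<L_0w$, let $W=G\cap S_1^-\cap\{|y-y_0|<\rho\}$. Let $a_1$, $a_2$, $a_3$ be the areas of the parts of its reduced boundary lying in $S_1^-\cap\{|y-y_0|<\rho\}$, in $S_1$, and in $\{|y-y_0|=\rho\}$. Then $a_3\le Cw$. We compare $G$ with $G\setminus W$ in the metric $g$, and $S_1^+$ with $S_1^+\cup W$ in the metric $g'$. This gives
\begin{equation}\label{two}
a_1\le a_2+a_3,\qquad a_2\le a_1-c\,\Per\big(G;\mathcal N\cap\{|y-y_0|<\rho\}\big)+a_3 .
\end{equation}
Consequently,
\begin{equation}\label{upper}
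\Per\big(G;\mathcal N\cap\{|y-y_0|<L_0w\}\big)\le Cw.
\end{equation}

Next, there are $R,c_1>0$ such that each $p\in\spt G\cap S_*$ with $|y_p-y_0|<L_0w-R$ satisfies
\begin{equation}\label{lower}
\Per\big(G;\mathcal N\cap\{|y-y_p|<R\}\big)\ge c_1 .
\end{equation}
Indeed, $S_*\subset\Sol$ is connected and $\Lambda_0$ acts on it cocompactly. So it contains a path from $p$ along which $x\to\infty$ and $|y-y_p|$ is uniformly bounded. Slide a ball of small fixed radius along this path, inside $\mathcal N$. The fraction of the ball occupied by $G$ is at least $c_0$ at the start, and is eventually zero. At a position where it equals $c_0$, the relative isoperimetric inequality gives \eqref{lower}.

Let $r=r(g,b)$ be as in Lemma \ref{slab}. By \eqref{upper} and \eqref{lower}, the second coordinates of the points $p$ above are covered by at most $Cw$ intervals of length $4R$. So, if $L_0$ is large, there are $y_-<y_0<y_+$ with $|y_\pm-y_0|<L_0w/2$ such that $\spt G$ misses $S_*\cap\{|y-y_\pm|<r\}$. By Lemma \ref{basic}(d), $G\cap S_*^-$ is subminimizing in $\{|y-y_\pm|<r\}$. By Lemma \ref{slab}, its support misses the planes $y=y_\pm$.

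Finally, let $W=G\cap S_0^-\cap\{y_-<y<y_+\}$. The first comparison in \eqref{two}, made with $S_0$ in place of $S_1$, now has $a_3=0$. It shows that adding $W$ to $S_0^+$ does not increase the perimeter. So $S_0^+\cup W$ also minimizes perimeter, and its boundary is a smooth minimal surface that agrees with $S_0$ outside a compact set. This boundary contains $S_0$ by unique continuation, and contains nothing else by the area comparison. Hence $W$ has volume zero. Since $\{z\le t\}\subset S_0^-$, the lemma follows.
\end{proof}

In Sol geometry, the lengths lost in successive periods form a geometric series.

\begin{theorem}\label{trough}
There is $L=L(g)\ge1$ with the following property. Let $\lambda>0$ and $z_1\le z_2$. Let $I$ be a bounded interval and $J$ an open interval centered at $y_0$, with
$$\lambda e^{z_1}|I|\ge1,\qquad|J|\ge Le^{2z_2}|I|.$$
If $G\subset I\times J\times[z_1,\infty)$ is subminimizing for $g_\lambda$ in $\R\times J\times(-\infty,z_2+L)$, then $\spt G$ has no point with $y=y_0$ and $z\le z_2$.
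\end{theorem}
\begin{proof}
By dilating $I$ and $J$, we may assume $\lambda=1$. Let $k$ be an integer with $\lfloor z_1/t\rfloor\le k\le\lfloor z_2/t\rfloor$. Suppose that $z\ge kt$ on the part of $\spt G$ over a subinterval of $J$. For the first $k$ this holds over all of $J$.

Apply the isometry $\tau^{-k}$ and then Lemma \ref{step}, with $w=e^{(k+1)t}|I|\ge1$. We obtain $z>(k+1)t$ after shortening the subinterval by $L_0e^te^{2kt}|I|$ at each end. The sum of these amounts over $k$ is at most $L_1e^{2z_2}|I|$, where $L_1=L_0e^t/(1-e^{-2t})$. Any $L>2L_1+1$ works.
\end{proof}

\section{Obstacles without contact}\label{Sec:Obs}

Fix $L$ for which Theorem \ref{trough} and its mirror version hold, and set
$$\eta=\frac1{e^2L},\qquad N=e^{2L+12}+\frac{20}\eta+20 .$$
From now on, distances are measured in the maximum norm of the coordinates.

Let $\rho=r_0e^{-kt}$ and $\Lambda=\rho^{-1}\Lambda_0$, where the integer $k$ is so large that the nonzero vectors of $\Lambda$ have norm at least $2N$. Then $\Lambda$ contains $(1,\pm e^{2kt})$ and $(e^{2kt},\pm1)$ for one choice of sign. Put $\Lambda_1=\Lambda$, and let $\Lambda_2$ be another coset of $\Lambda$ in $\frac12\Lambda$. Thus $\dist(\Lambda_1,\Lambda_2)\ge N$. Since the axes are dense in $\R^2/\Lambda$, there is $R_0$ such that
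\begin{equation}\label{dense}
\begin{array}{c}
\text{every segment of length at least $R_0$ parallel to an axis}\\
\text{passes within $1/40$ of $\Lambda_1$ and within $1/40$ of $\Lambda_2$.}
\end{array}
\end{equation}

Let $s$ be a large multiple of $6t$, and set
$$A=D_s,\qquad\delta=e^{-s}/100,\qquad d(x)=1-|x|.$$
Since ${\rm GL}_2(\Z/2\Z)$ has order $6$, we have $A\Lambda_i=\Lambda_i$. We take $s$ so large that
$$s>2L+10,\qquad\eta e^{s/2}>200R_0,\qquad e^{-s}(1+e^{2kt})<1/20.$$
The last condition and $5\delta e^s=1/20$ give
\begin{equation}\label{ends}
\dist(A(x,y),\Lambda)<1/10\qquad\text{if }0\le d(x)\le5\delta,\ |y|\le1 .
\end{equation}

The next lemma chooses the positions of the walls.

\begin{lemma}\label{posts}
There is a finite set $\mathcal X\subset(-1,1)$ such that:
\begin{enumerate}
\item[(i)] If $d(x_0)\ge\delta$, there are $x_\pm\in\mathcal X$ with $x_-<x_0<x_+$ and $x_+-x_-<\eta\,d(x_0)$.
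\item[(ii)] If $x\in\mathcal X$ and $|y|\le1$, then $\dist(A(x,y),\Lambda_2)>3$ and $\dist(A^2(x,y),\Lambda)<1/10$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $I$ be either of the open intervals of length $\eta\,d(x_0)/2$ with endpoint $x_0$. The segment $A(I\times\{0\})$ has length $\ell\ge\eta/200$.

If $\ell<10$, this segment lies within $20/\eta+10$ of one of the points $A(\pm1,0)$. By \eqref{ends} and the choice of $N$, it is at distance at least $4$ from $\Lambda_2$. If $\ell\ge10$, a piece of length $10$ meets at most one square of half-side $4$ centered on $\Lambda_2$.

In both cases, some subsegment of length at least $\eta/200$ is at distance at least $4$ from $\Lambda_2$. By \eqref{dense}, its image under $A$ passes within $1/40$ of $\Lambda$. So $I$ contains a point satisfying (ii), and we obtain $x_\pm$. The inequalities in (i) are open conditions on $x_0$, so finitely many pairs suffice.
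\end{proof}

Let $\mathcal Y$ be the set given by the mirror version of Lemma \ref{posts}, in which $A^{-1}$ replaces $A$. Set
$$Q(a)=\{(x,y):d(x)\ge a,\ d(y)\ge a\},\qquad h(x,y)=\frac12\log\frac{d(y)}{d(x)} .$$
Our basic obstacle $T$ and its core $T_0\subset{\rm int}\,T$ are
\begin{align*}
T&=\{(u,z):u\in Q(\delta),\ |z-h(u)|\le1\},\\
T_0&=\{(u,z):u\in Q(3\delta/2),\ |z-h(u)|\le3/4\}.
\end{align*}
Note that
\begin{equation}\label{boxes}
[-\tfrac12,\tfrac12]^3\subset T\subset[-1,1]^2\times[-\tfrac s2-4,\tfrac s2+4].
\end{equation}
We need three more compact subsets of $Q(\delta/2)\times\R$:
\begin{itemize}
\item $\Pi$ is the union of the four sets
$$\begin{array}{ll}
\{d(x)\le5\delta,\ z=s\},&\{x\in\mathcal X,\ z=2s\},\\
\{d(y)\le5\delta,\ z=-s\},&\{y\in\mathcal Y,\ z=-2s\}.
\end{array}$$
It will lie inside other copies of $T$.
\item $\mathcal R$ is the band $\{|z-h|\le L+2\}$, together with all vertical segments joining it to $\Pi$. The band lies in $\{|z|<s\}$. All our comparisons take place near $\mathcal R$.
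\item $\widehat T\subset\mathcal R$ is the union of $T$ and the two segments $\{d(x)=\delta,\ y=0,\ h\le z\le s\}$.
\end{itemize}

To treat non-unimodular groups at the same time, set $A_\sigma=e^{\sigma s}A$.

\begin{lemma}\label{UV}
There are bounded open sets $U\supset T_0\cup\Pi$ and $V\supset\mathcal R\cup U$, and $\sigma_0\in(0,1/2)$, such that for $|\sigma|\le\sigma_0$:
\begin{enumerate}
\item[(a)] If $(u,z)\in U\setminus T$, there is an integer $j$ with $|j|\le2$, $|z-js|<1/2$ and $\dist(A_\sigma^ju,\Lambda)<1/10$.
\item[(b)] If $(u,z)\in V$, $j\in\Z$ and $|z-js|\le s/2+4$, then $|j|\le2$ and $\dist(A_\sigma^ju,\Lambda_2)>3$.
\end{enumerate}
\end{lemma}
\begin{proof}
By compactness it is enough to take $\sigma=0$, and to check (a) on $\Pi$ and (b) on $\mathcal R$. The first follows from \eqref{ends}, Lemma \ref{posts}(ii) and their mirror versions.

For (b), we may assume $j\ge0$. The case $j=0$ is clear, and $j\ge3$ cannot occur because $z\le2s$. If $j=2$, then $z>s$, so $x\in\mathcal X$ and $A^2u$ is within $1/10$ of $\Lambda$.

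Let $j=1$. If $x\in\mathcal X$ or $d(x)\le5\delta$, use Lemma \ref{posts}(ii) or \eqref{ends}. Otherwise $h(u)+L+2\ge z\ge s/2-4$, which gives $e^sd(x)\le e^{2L+12}$. Then $Au$ is within $e^{2L+12}+1$ of $\Lambda$, and (b) follows from the choice of $N$.
\end{proof}

None of these sets depends on $\lambda$. We now show that a subminimizing set which avoids $U$ stays away from the whole obstacle.

\begin{theorem}\label{nocontact}
For every sufficiently large $\lambda$ there is $\eps>0$ with the following property. Let $g'$ be a metric that is uniformly $\eps$-close to $g_\lambda$ on $V$. If $G$ is $\eps$-subminimizing for $g'$ in $V$ and $G\cap U=\emptyset$, then $\dist(\spt G,\widehat T)\ge\eps$.
\end{theorem}
\begin{proof}
By Lemma \ref{basic}(b), it suffices to prove that $\spt G\cap\widehat T=\emptyset$ when $G$ is subminimizing for $g_\lambda$ and disjoint from $U$.

Choose $\kappa>0$ such that the closed $\kappa$-neighborhoods of $T_0\cup\Pi$ and of $\mathcal R$ lie in $U$ and $V$, respectively. For $\lambda\kappa\ge r(g,2s)$ we claim:
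\begin{equation}\label{walls}
\text{$\spt G$ misses each vertical segment in $\mathcal R$ with both ends in $T_0\cup\Pi$.}
\end{equation}
Indeed, let $Q$ be the open square of half-side $\kappa$ centered at the projection of the segment. By Lemma \ref{basic}(d), the part of $G$ between the heights of the two ends is subminimizing in $Q\times\R$. Now \eqref{walls} follows from Lemma \ref{slab}, after dilating by $\lambda$.

We also take $\lambda$ so large that distinct points of $\mathcal X$, and distinct points of $\mathcal Y$, are at distance at least $e^s/\lambda$. This ensures the first inequality of Theorem \ref{trough} in each application below.

Let $(x_0,y_0)\in Q(\delta)$ and $h_0=h(x_0,y_0)$. On each rectangle $I\times J$ that we use, the ratios $d(x)/d(x_0)$ and $d(y)/d(y_0)$ lie in $[1/2,3/2]$. Hence $|h-h_0|\le\frac12\log3<\frac34$ there.

\medskip\noindent{\it Case 1: $(x_0,y_0)\in Q(3\delta)$.} Let $I=[x_-,x_+]$ be given by Lemma \ref{posts}, and let $J$ be the open interval of length $d(y_0)$ centered at $y_0$. The box $I\times J\times[h_0,h_0+1+L]$ lies in $\mathcal R$, and its bottom face lies in $T_0$. By \eqref{walls}, $\spt G$ misses the walls $\{x_\pm\}\times J\times[h_0,2s]$.

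By Lemma \ref{basic}(d), the part of $G$ in the box is subminimizing in $\R\times J\times(-\infty,h_0+1+L)$. Moreover,
$$Le^{2(h_0+1)}|I|\le Le^2\,\frac{d(y_0)}{d(x_0)}\,\eta\,d(x_0)=|J|.$$
Theorem \ref{trough} shows that $\spt G$ misses $\{(x_0,y_0)\}\times[h_0,h_0+1]$. The mirror argument gives the same for $[h_0-1,h_0]$.

\medskip\noindent{\it Case 2: $d(x_0)\le3\delta$.} Let $I$ be the open interval of length $d(x_0)$ centered at $x_0$. Let $J=[y_-,y_+]$, where $y_\pm\in\mathcal Y$, $y_-<y_0<y_+$ and $|J|<\eta\,d(y_0)$. On $I$ we have $\delta/2\le d\le5\delta$. So the box $I\times J\times[h_0-1-L,s]$ lies in $\mathcal R$, and its top face lies in $\Pi$. By \eqref{walls}, $\spt G$ misses the walls $I\times\{y_\pm\}\times[-2s,s]$. Also,
$$Le^{-2(h_0-1)}|J|\le Le^2\,\frac{d(x_0)}{d(y_0)}\,\eta\,d(y_0)=|I|.$$
By Lemma \ref{basic}(d) and the mirror version of Theorem \ref{trough}, $\spt G$ misses $\{(x_0,y_0)\}\times[h_0-1,s]$.

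\medskip
The case $d(y_0)\le3\delta$ is the mirror image of Case 2. Together these cases cover $\widehat T$.
\end{proof}

It remains to arrange copies of $T$ in two families. For $|\sigma|\le\sigma_0$ and each $\ell\in\Lambda_i$, choose a point $v_\ell$ within $1/10$ of $\ell$ such that
\begin{equation}\label{centers}
\dist(A_\sigma^jv_\ell,\Lambda_i)\le1/10\qquad\text{for }|j|\le2 .
\end{equation}

When $\sigma=0$ we take $v_\ell=\ell$. In general, we use \eqref{dense} twice. First move $\ell$ in the $x$-direction by at most $1/40$, to bring its image under $A_\sigma$ within $1/40$ of $\Lambda_i$. Then move that image in the $x$-direction by at most $1/40$, to do the same for the next image. This gives $\alpha$ with $|\alpha|\le1/20$ such that $A_\sigma^j(\ell+(\alpha,0))$ is within $1/20$ of $\Lambda_i$ for $j=1,2$. In the same way we find $\beta$ with $|\beta|\le1/20$ such that $A_\sigma^j(\ell+(0,\beta))$ is within $1/20$ of $\Lambda_i$ for $j=-1,-2$. Since $A_\sigma$ contracts the $y$-direction and $A_\sigma^{-1}$ the $x$-direction, $v_\ell=\ell+(\alpha,\beta)$ satisfies \eqref{centers}.

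For $j\in\Z$, $\ell\in\Lambda_i$ and $i=1,2$, define
$$\gamma_{j,\ell}(u,z)=\big(A_\sigma^{-j}(u+v_\ell),\,z+js\big),\qquad K_i=\bigcup_{j\in\Z,\ \ell\in\Lambda_i}\gamma_{j,\ell}(T).$$
These unions are locally finite, so $K_1$ and $K_2$ are closed.

\begin{lemma}\label{colors}
If $\ell\in\Lambda_i$, then $\gamma_{j,\ell}(U)\subset K_i$ and $\gamma_{j,\ell}(V)\cap K_{3-i}=\emptyset$. In particular, $K_1\cap K_2=\emptyset$.
\end{lemma}
\begin{proof}
Both $K_1$ and $K_2$ are invariant under $(u,z)\mapsto(A_\sigma^{-1}u,z+s)$, so it is enough to consider $\gamma_{0,\ell}$.

Let $(u,z)\in U\setminus T$, and take $j$ from Lemma \ref{UV}(a). By \eqref{centers}, $A_\sigma^j(u+v_\ell)$ is within $3/10$ of $v_{\ell'}$ for some $\ell'\in\Lambda_i$. By \eqref{boxes}, $\gamma_{0,\ell}(u,z)\in\gamma_{j,\ell'}(T)$.

Now suppose that $(u,z)\in V$ and $\gamma_{0,\ell}(u,z)\in\gamma_{j,\ell'}(T)$ with $\ell'\in\Lambda_{3-i}$. Then $|z-js|\le s/2+4$, so $|j|\le2$. Also $A_\sigma^j(u+v_\ell)$ is within $1$ of $v_{\ell'}$. Since $\Lambda_{3-i}-\Lambda_i=\Lambda_2$, we get $\dist(A_\sigma^ju,\Lambda_2)\le6/5$. This contradicts Lemma \ref{UV}(b).
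\end{proof}

\section{Stable surfaces in three-manifolds}\label{Sec:Stable}

\begin{theorem}\label{main}
Let $M$ be a closed three-manifold that admits Sol geometry, endowed with an arbitrary Riemannian metric. There are a finite cover $M'$ and $H_0>0$ such that, for every $H\in[0,H_0]$, $M'$ contains a closed, connected, embedded, stable $H$-surface whose fundamental group maps onto a finite index subgroup of $\pi_1(M)$.
\end{theorem}
\begin{proof}
We may assume $M=(\Gamma\backslash\Sol,g)$. Take $\sigma=0$ and $\lambda=2n\rho$, where the integer $n$ is large enough for Theorem \ref{nocontact}, and set $H_0=\eps/2$. The metric $g_\lambda$ is invariant under $\tau$ and under the translations in $\frac1{2n}\Lambda$. Hence all the maps $\gamma_{j,\ell}$ are isometries.

Let $\Gamma'=\Lambda\rtimes s\Z$. The manifold $M'=(\Gamma'\backslash\Sol,g_\lambda)$ is isometric to the cover of $M$ associated with $2n\Lambda_0\rtimes s\Z$. The sets $K_1$ and $K_2$ descend to disjoint compact subsets of $M'$. Minimize $\Per-2H\,\Vol$ among the subsets of $M'$ that contain $K_1$ and miss $K_2$. Let $E\subset\Sol$ be the preimage of a minimizer.

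The group $\Gamma'$ is residually finite, so each compact subset of $\Sol$ embeds in some finite regular cover of $M'$. By the lifting principle, $E$ minimizes under all compactly supported modifications that respect the obstacles. Thus $\Sol\setminus E$ is $2H$-subminimizing off $K_2$, and $E$ is $2H$-subminimizing off $K_1$.

By Lemma \ref{colors}, Theorem \ref{nocontact} applies to $\gamma_{j,\ell}^{-1}(\Sol\setminus E)$ if $\ell\in\Lambda_1$, and to $\gamma_{j,\ell}^{-1}(E)$ if $\ell\in\Lambda_2$. Up to a null set, $E$ contains a neighborhood of $\gamma_{j,\ell}(\widehat T)$ in the first case, and misses such a neighborhood in the second. So $\partial E$ avoids both obstacles, and it projects to a smooth, closed, embedded, stable $H$-surface in $M'$.

It remains to select a component. By \eqref{ends}, the two segments of $\widehat T$ end in two different copies $\gamma_\pm(T)$, where $\gamma_\pm\in\Gamma'$ both raise $z$ by $s$. So the component $E_1$ of $E$ containing $T$ is invariant under $\gamma_\pm$. Now $\gamma_+\gamma_-^{-1}$ is a nonzero horizontal translation. Its conjugate by $\gamma_+$ is linearly independent of it, because $\Lambda$ contains no eigenvector of $A$. Hence the stabilizer of $E_1$ has finite index in $\Gamma'$. The same holds for a component $E_2$ of $\Sol\setminus\overline E$ that meets $K_2$.

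Each component of $\partial E$ separates $\R^3$. A path from $E_1$ to $E_2$ transverse to $\partial E$ crosses it an odd number of times. So the components that separate $E_1$ from $E_2$ form a finite nonempty set. A finite index subgroup of $\Gamma'$ permutes them. Therefore any such component $\widetilde\Sigma$ has a stabilizer of finite index, and its projection to $M'$ is the required surface.
\end{proof}

These surfaces are orientable, and lattices in $\Sol$ are solvable but not abelian. So the surfaces have genus at least two and are compressible.

\begin{corollary}\label{sol}
For every left invariant metric on $\Sol$ and every small $H\ge0$, there is a complete, connected, properly embedded, stable $H$-surface in $\Sol$ that is invariant under a cocompact lattice.
\end{corollary}
\begin{proof}
The metric descends to $\Gamma\backslash\Sol$, and we take the surface $\widetilde\Sigma$ above. The first eigenfunction of the stability operator of the closed quotient lifts to a positive supersolution on $\widetilde\Sigma$. Hence $\widetilde\Sigma$ is stable (see \cite{FCS} or \cite[Lemma 2.1]{MPR}).
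\end{proof}

\begin{corollary}\label{area}
Let $M$ be as in Theorem \ref{main}. There is a sequence of closed, connected, two-sided stable minimal surfaces, each embedded in a finite cover of $M$, whose images in $M$ have areas tending to infinity.
\end{corollary}
\begin{proof}
We may assume $M=(\Gamma\backslash\Sol,g)$. For $H=0$ and each large $n$, dilate $\widetilde\Sigma$ by $\lambda=2n\rho$ to obtain $\widetilde\Sigma_n\subset(\Sol,g)$. Its stabilizer $\Gamma_n$ in $\Gamma$ has finite index. By unique continuation, the image of $\widetilde\Sigma_n$ in $M$ has the same area as $\Gamma_n\backslash\widetilde\Sigma_n$.

Suppose that these areas are bounded along a subsequence. By the curvature estimate for stable surfaces \cite{Sch}, the diameters are bounded too. Then, up to conjugacy, $\Gamma_n$ is generated by elements of a fixed finite set. So its index is at most some $m$, and $\Gamma_n\supset m!\,\Lambda_0$. But $\widetilde\Sigma_n$ meets the plane $z=0$ and misses the square $[-n\rho,n\rho]^2\times\{0\}$. This is impossible for large $n$.
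\end{proof}

Finally, recall that the canonical metric of $\R^2\rtimes_B\R$ is $|e^{-zB}du|^2+dz^2$.

\begin{theorem}\label{nonuni}
Let $B_0$ be a real $2\times2$ matrix with trace zero and negative determinant. There is $H_0>0$ such that, for every $B$ close enough to $B_0$ and every $H\in[0,H_0]$, the group $\R^2\rtimes_B\R$ with its canonical metric contains a complete, connected, noncompact, properly embedded, stable $H$-surface.
\end{theorem}
\begin{proof}
After a homothety and a linear change of $u$, both continuous in $B$ near $B_0$, the metric becomes
$$g^B=e^{2\sigma z}\,\mathfrak b(D_zdu)+dz^2 .$$
Here the number $\sigma$ and the positive definite quadratic form $\mathfrak b$ depend continuously on $B$, and $\sigma=0$ at $B_0$. Carry out Section \ref{Sec:Obs} for $g=g^{B_0}$, and fix $\lambda$ and $\eps$ as in Theorem \ref{nocontact}. For $B$ close to $B_0$ we have $|\sigma|\le\sigma_0$, and $g^B_\lambda$ is $\eps$-close to $g_\lambda$ on $V$. The metric $g^B_\lambda$ is isometric to $g^B$, and all the maps $\gamma_{j,\ell}$ preserve it.

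Let $0\le2H\le\eps$, and exhaust $\R^3$ by balls $O_k$. Let $E_k\subset O_k$ minimize $\Per(\,\cdot\,;O_k)-2H\,\Vol$, for the metric $g^B_\lambda$, among the sets that contain $K_1\cap O_k$ and miss $K_2$. Once $\gamma_{j,\ell}(V)\subset O_k$, Lemma \ref{colors} and Theorem \ref{nocontact} keep $\partial E_k$ out of a neighborhood of $\gamma_{j,\ell}(T)$ that does not depend on $k$.

A subsequence therefore converges to a set $E$ that contains a neighborhood of $K_1$, misses a neighborhood of $K_2$, and locally minimizes $\Per-2H\,\Vol$ off $K_1\cup K_2$. Its boundary is a nonempty, properly embedded, stable $H$-surface. Let $\Sigma$ be a component.

If $\Sigma$ were compact, the normal components of the Killing fields $\partial_x$ and $\partial_y$ would vanish at a highest point. On a closed connected stable surface, a Jacobi function with a zero vanishes identically. So $\Sigma$ would be invariant under all horizontal translations, which is absurd.
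\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{basic}]
(a) Let $v(r)=\Vol(G\cap B_r)$. Removing $G\cap B_r$ from $G$ and using the isoperimetric inequality gives $c\,v^{2/3}\le2v'+v$ for almost every $r$. For small $r$ the last term can be absorbed. Since $v>0$, integration gives $v(r)\ge c'r^3$.

(b) Removing balls gives local perimeter bounds. So a subsequence converges to some $G$, and using $g$ in place of $g_k$ causes errors $o(1)$. Let $G'=G\setminus W$ be a competitor of locally finite perimeter. After passing to a further subsequence, choose a smooth domain $B$ with $W\Subset B\Subset O$ such that the area of $(G_k\triangle G)\cap\partial B$ tends to zero.

Replacing $G_k$ by $G_k\cap G'$ in $B$ gives $\Per(G_k;B)\le\Per(G_k\cap G';B)+o(1)$. By \eqref{submod}, $\Per(G_k\cup G';B)\le\Per(G';B)+o(1)$. Since $G_k\cup G'\to G$, lower semicontinuity gives $\Per(G;B)\le\Per(G';B)$. The assertion on supports follows from (a).

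(c) After a $C^2$-small change of $\Phi$, we may assume that the local minimum is strict, with value $0$. For small $a>0$, the part $W$ of $G\cap\{\Phi<a\}$ near the minimum point is relatively compact and has positive volume. Apply the divergence theorem to $\nabla\Phi/|\nabla\Phi|$ on $W$, for generic $a$. It shows that the face of $W$ in $\{\Phi=a\}$ has less area than the rest of its boundary. So removing $W$ decreases the perimeter of $G$, a contradiction.

(d) Up to a null set, any $W\subset G\cap\Omega$ with $W\Subset O'$ is compactly contained in $\Omega\cap O$. There $G\cap\Omega$ and $G$ coincide.
\end{proof}

\begin{proof}[Proof of Lemma \ref{fibers}]
(a) Let $\mathcal A$ be the class of sets of finite perimeter in $\widehat M$ that contain $\{z>b\}$ and miss $\{z<-b\}$ for some $b$. Take a mass minimizing integral cycle in the homology class of the torus $\{z=0\}$ in $\Gamma\backslash\Sol$. Its preimage in $\widehat M$ is the boundary of a locally bounded integer valued function $v$ with $v\circ\tau=v+1$. By the coarea formula, its mass equals $\Per(\{v\ge0\})$. The boundary of every member of $\mathcal A$ projects to a cycle in the same class. So $\{v\ge0\}$ minimizes perimeter in $\mathcal A$.

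The boundary of a minimizer is smooth, and one of its components separates the ends. By minimality there are no other components. So the minimizers are exactly the sets $S^+$ with $S$ a least fiber.

If $F$ and $F'$ are minimizers, so is $F\cap F'$, by \eqref{submod}. Its boundary touches $\partial F$ or $\partial F'$ from one side, and so coincides with it by the maximum principle. Hence $F$ and $F'$ are nested, and their boundaries are disjoint or equal.

(b) The projection $S\to\mathbb T^2$ has degree $\pm1$. It is therefore onto on fundamental groups, and the preimage of $S$ is connected. Part (a) also holds for $n\Lambda_0\rtimes t\Z$. By the lifting principle, $S^+$ minimizes in every cover $n\Lambda_0\backslash\Sol$. Each compact subset of $\Sol$ embeds in one of these covers.

(c) The surfaces are connected, minimal and of bounded area. By the monotonicity formula they stay in a compact set. The claim then follows from compactness and regularity for perimeter minimizers.

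(d) Suppose that some point lies on no least fiber. By (a) and (c), there is a highest least fiber below it and a lowest one above it. These form a gap.

Otherwise, each least fiber $S$ is a smooth limit of least fibers disjoint from it. So it has a positive Jacobi function, which spans the kernel of its stability operator. Let $H(\psi)$ be the mean curvature of the normal graph of $\psi$ over $S$. The inverse function theorem applies to
$$(\psi,c)\longmapsto\Big(H(\psi)-c,\ \int_S\psi\Big).$$
It gives a smooth foliation of a neighborhood of $S$ by constant mean curvature graphs, which includes all minimal graphs close to $S$. Every point near $S$ lies on a least fiber close to $S$, so the leaves are least fibers. Thus the least fibers form a smooth foliation by compact leaves that separate the ends. Its leaf space is a line, and this gives $f$.
\end{proof}

\end{document}
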